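\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}_\infty}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Andr\'e--Oort Conjecture for Anderson Modular Varieties}
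\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the Andr\'e--Oort problem for pure Anderson modules of rank $r$ and
dimension $d$, the function field counterparts of abelian varieties. For coprime
$r$ and $d$ we prove that an irreducible subvariety of the moduli space has
Zariski dense CM points if and only if it is special. No separability is assumed,
and the case $d=1$ is Breuer's conjecture. Without coprimality the statement
fails, because of inseparable complex multiplication: we construct families over
affine spaces whose CM points are exactly the points rational over a global
field. In particular, the existence of a CM member in a family is undecidable. If
$r$ is a power of the odd characteristic $p$, the Andr\'e--Oort statement holds
if and only if $p\nmid d$.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{The Andr\'e--Oort conjecture over function fields}
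The Andr\'e--Oort conjecture, now a theorem \cite{PST}, characterizes the special
subvarieties of a Shimura variety by the density of their CM points. Breuer proved
an analogue for products of Drinfeld modular curves in odd characteristic
\cite{Br1}. In \cite{Br2} he conjectured one for all Drinfeld modular varieties
and proved it for curves, and also under conditions at fixed primes. Hubschmid
\cite{Hu} proved this conjecture for CM points with separable CM field. More
recently Binyamini, Novikov and Saettone \cite{BNS1,BNS2} recovered the case of
products of curves by the Pila--Zannier method.

All these results concern Drinfeld modules, which have dimension one. In higher
dimension the role of abelian varieties is played by Anderson's pure $t$-modules
\cite{An}. For the uniformizable ones the Manin--Mumford conjecture was proved by
Saettone \cite{Sa}. We are not aware of a published result on the Andr\'e--Oort
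problem in dimension greater than one. It turns out that the answer depends on the
rank and the dimension, and that inseparability can be a real obstruction.

\subsection*{Anderson modular varieties}
Let $A=\Fq[t]$ and $F=\Fq(t)$, of characteristic $p$, and let $\theta$ be the
image of $t$ in the completed algebraic closure $\C$ of $F_\infty=\Fq((1/t))$. Fix
$0<d<r$. A \emph{motive of type $(r,d)$} over a field $K\supset\Fq(\theta)$ is a
free $K[t]$-module $M$ of rank $r$ with an injective map $\tau\colon M^{(1)}\to M$
from its $q$-Frobenius twist, such that
\begin{itemize}
\item the cokernel of $\tau$ has dimension $d$ and is killed by $t-\theta$;
\item $M$ is pure: $M\otimes\overline K((1/t))$ has a lattice $W$ with
$\tau^{rn}W=t^{dn}W$ for some $n\ge1$.
\end{itemize}
Geometrically these are the motives of pure $t$-modules of rank $r$ and dimension
$d$ for which $t$ acts on the Lie algebra as a scalar. We say that $M$ has
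\emph{CM} if $\End^0(M):=\End(M_{\overline K})\otimes_AF$ contains a product of
fields of total degree $r$ over $F$.

If $\gcd(r,d)=1$, motives of type $(r,d)$ with level structure are parametrized by
a smooth variety $S$ of dimension $d(r-d)$, which we call an \emph{Anderson
modular variety}. Near a CM point $x$ the period map $y\mapsto\ff_y$ identifies
$S(\C)$ with an open subset of the Grassmannian of $d$-planes in $V\otimes_F\C$,
where $V\cong F^r$ is the Betti realization. Let $Y\subset S$ be an irreducible
subvariety over $\Fb$ which is smooth at $x$, and let $G\subset\GL(V)$ be the
motivic Galois group of its generic member. We call $Y$ \emph{special} if, for
some such $x$, a neighbourhood of $x$ in $Y$ corresponds to a neighbourhood of
$\ff_x$ in the orbit $G(\C)\ff_x$. The group and its orbit play the role of a
Shimura subdatum. The possible derived groups are described in
Theorem~\ref{th:mon}.

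\subsection*{Andr\'e--Oort conjecture for Anderson modular varieties}
\begin{main}\label{th:A}
Let $\gcd(r,d)=1$. An irreducible subvariety of $S_{\C}$ contains a Zariski dense
set of CM points if and only if it is special.
\end{main}

\begin{maincor}\label{cor:B}
Breuer's conjecture holds for all Drinfeld modular varieties.
\end{maincor}

The hypothesis on $r$ and $d$ cannot be dropped.

\begin{main}\label{th:C}
Put $m=\gcd(r,d)-1$ and $r_0=r/(m+1)$. Assume that $p\mid r_0$, and let
$k=\Fq(\vartheta)$ with $\vartheta^{r_0}=\theta$. There is an algebraic family
$(M_c)_{c\in\mathbb A^m}$ of uniformizable motives of type $(r,d)$ with the
following properties.
\begin{enumerate}
\item[(i)] Its period map is an algebraic immersion.
\item[(ii)] $M_c$ has CM if and only if $c\in k^m$.
\item[(iii)] If $m\ge2$, there is a curve $Z\subset\mathbb A^m$ with infinitely
many CM points whose period image is nowhere open in an orbit of an algebraic
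subgroup of $\GL_r(\C)$. Moreover $Z$ has the same generic motivic Galois group as
a plane containing it.
\end{enumerate}
\end{main}

So $Z$ is neither homogeneous nor a component of a Hodge locus. If $p$ is odd and
$r$ is a power of $p$, every $d$ is covered by one of the two theorems, and the
Andr\'e--Oort statement holds exactly when $p\nmid d$. By (ii), every affine
variety with dense $k$-points is the Zariski closure of a set of CM points. Since
Hilbert's tenth problem for $k$ is unsolvable \cite{Ph,Vi}, no algorithm decides,
given $m$ and a subvariety of $\mathbb A^m_k$, whether it contains a CM point.

The generic member in Theorem~\ref{th:C} is not semisimple. We do not treat the
remaining non-coprime types, nor generically semisimple families of non-coprime
type.

\subsection*{Sketch of the proof of Theorem~\ref{th:A}}
As in \cite{EY,KY,Br2,Hu}, we compare Galois conjugation with Hecke operators. To
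a subvariety $Z$ and a prime $w$ we attach the group
$\cG_w\subset\GL_r(F_w)$ of all Hecke operators that preserve a lift of $Z$ to
infinite level.

\subsubsection*{Geometric criterion}
The derived group $N$ of $G$ is a product of Weil restrictions of groups $\SL_a$.
If $\cG_w$ is unbounded modulo the centre, then $Z$ is locally stable under one of
the factors. A slice transversal to its orbits again has dense CM points, and we
conclude by induction on $\dim Z$.

\subsubsection*{A fixed prime}
The obstacle met in \cite{Hu} is that an inseparable CM field has no prime of
local degree one, so that the available Hecke operators may have finite order
modulo the centre. We use these operators anyway. At a large fixed prime $w$ the
monodromy fixes only one point of the building, so any operator that moves this
point makes $\cG_w$ unbounded. If $\cG_w$ is bounded, it follows that the CM points
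in a dense open subset of $Z$ are separable over the generic endomorphism field,
and that their Tate modules at $w$ are stable under the reflex norms of units.

\subsubsection*{Good primes}
At a small split prime depending on the CM point, B\'ezout's theorem places the
point on a subvariety of positive dimension to which the criterion applies. This
subvariety contains nearby isogenous points which violate the stability at $w$.
Hence $\cG_w$ is unbounded. No estimate for the degrees of special subvarieties is
needed.

\subsection*{Failure in the non-coprime case}
For $r=pd$ the family in Theorem~\ref{th:C} consists of the $t$-modules on which
$t$ acts by $(\vartheta+n+\tau)^p$, for certain matrices $n$ with $n^2=0$. As
modules over $\Fq[s]$, where $s^p=t$, they are extensions of Carlitz modules of
the kind studied as prolongations in \cite{Ma}. The derivation $d/ds$ is linear
over $\Fq[t]$. It splits such an extension up to isogeny precisely when the
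entries of $n$ lie in $k$.

\subsection*{Organization of the paper}
Section~\ref{s:pre} lists the results we quote. Section~\ref{s:S} constructs $S$,
and Section~\ref{s:CM} describes the Galois action on CM points. Monodromy groups
are determined in Section~\ref{s:mon} and used for the geometric criterion in
Section~\ref{s:geom}. Section~\ref{s:primes} produces the Hecke operators.
Theorem~\ref{th:A} is proved in Section~\ref{s:proof}, and Theorem~\ref{th:C} in
Section~\ref{s:counter}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and conventions}
\begin{itemize}
\item We put $z=t-\theta$. The field $\C$ is an $F$-algebra by $t\mapsto\theta$,
and $\C[[z]]$ is one by $t\mapsto\theta+z$. We write $\Fb$ for the algebraic
closure of $F$ in $\C$, and $\Gal(\Fb/K)$ for $\mathrm{Aut}(\Fb/K)$.
\item A \emph{prime} is a place $w\ne\infty$ of $F$ not dividing the level. Its
norm is $|w|$. The subscript $w$ denotes completion at $w$.
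\item For a finite extension $K/F$, $O_K$ is the integral closure of $A$. If $p^e$
is the inseparable degree, then $K$ is separable over its subfield $F^{1/p^e}$. A
prime \emph{splits} in $K$ if the number of places above it is the separable
degree of $K/F$.
\item Subvarieties are closed and, unless otherwise stated, defined over $\Fb$. A
$\C$-point of an irreducible subvariety is \emph{generic} if it lies on no smaller
one. By Baire's theorem generic points are dense in the analytic topology.
\item The degree of a closed subset of affine space is the sum of the degrees of
all its irreducible components.
\end{itemize}

\subsection{Realizations}
We refer to \cite{HJ} for the following. A motive $M$ over $\C$ is
\emph{uniformizable} if $\Lambda=(M\otimes\C\langle t\rangle)^\tau$ has rank $r$
over $A$. Then $\Lambda_w$ is the Tate module $T_w(M)$. We put $V=\Lambda\otimes F$.
There is a canonical isomorphism
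$\pp:=V\otimes_F\C[[z]]\cong M^{(1)}\otimes\C[[z]]$, and the Hodge--Pink lattice
is $\qq=\tau^{-1}(M\otimes\C[[z]])\subset\pp[1/z]$. For type $(r,d)$ we have
$\pp\subset\qq\subset z^{-1}\pp$, and $\qq$ is determined by the \emph{period
point}
\[\ff=z\qq/z\pp\subset V\otimes_F\C,\qquad \ff\cong\operatorname{coker}\tau.\]

\begin{theorem}[Anderson, Pink; see \cite{HJ}]\label{th:HP}
The functor $M\mapsto(V,\qq)$ extends to an exact tensor functor on the Tannakian
category of uniformizable motives up to isogeny. The morphisms between pure
objects of equal weight are the $F$-linear maps carrying $\qq$ into $\qq'$.
\end{theorem}

\begin{theorem}[\cite{Tag,Tam,St}]\label{th:Tate}
Let $M$ be a motive over a finitely generated subfield $K$ of $\C$. The commutant
of the Galois action on $T_w(M)\otimes F_w$ is $\End_K(M)\otimes F_w$. The Zariski
closure of the Galois image is the Tannakian group of $M$ over $K$ for the
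$w$-adic realization.
\end{theorem}

For uniformizable $M$ let $G(M)\subset\GL(V)$ be the identity component of the
Tannakian group for the Betti realization. It is a smooth $F$-group with commutant
$\End^0(M)$. It is the whole Tannakian group if $K$ is large enough.

\subsection{Three theorems of Pink}
\begin{theorem}[\cite{Pi4}]\label{th:isog}
Let $M$ be a semisimple motive over a finite extension $K$ of $F$. The submotives
of $M$ over $K$ of full rank, with quotient killed by a non-zero element of $A$,
lie in finitely many isomorphism classes.
\end{theorem}

\begin{theorem}[{\cite[Theorem 0.2]{Pi2}}]\label{th:compact}
Let $R$ be a finite product of local fields and $P$ a group over $R$ whose fibres
are groups $\PGL_a$, $a\ge2$. Let $\Gamma\subset P(R)$ be compact and Zariski
dense in each fibre. Then there are a closed subring $R_0$, which is a product of
local fields and over which $R$ is finite, and a model $H$ of $P$ over $R_0$, such
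that $\Gamma\subset H(R_0)$ and the closure of the commutator group of $\Gamma$ is
open in $\widetilde H(R_0)$. Here $\widetilde H$ is the simply connected cover.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.2]{Pi3}}]\label{th:prasad}
Let $k$ be a local field. An open subgroup of $\SL_a(k)$ which is normalized by an
unbounded subgroup of $\PGL_a(k)$ is equal to $\SL_a(k)$.
\end{theorem}

\section{Anderson modular varieties}\label{s:S}
From here to the end of Section~\ref{s:proof} we assume $\gcd(r,d)=1$.

\subsection{Construction}
\begin{lemma}\label{l:simple}
A motive $M$ of type $(r,d)$ over an algebraically closed field $K$ is simple, and
$\End^0(M)$ is a field of degree dividing $r$ with one place above $\infty$.
\end{lemma}
\begin{proof}
The isocrystal $M\otimes K((1/t))$ has rank $r$ and slope $d/r$, so it is simple.
Hence $M$ is simple and $\End^0(M)$ is a division algebra. It acts on
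$M\otimes K(t)$ and on $\operatorname{coker}\tau$, so its index divides $r$ and
$d$. Thus it is a field $L$. Frobenius permutes the factors of $L\otimes_FK(t)$
transitively, so $M\otimes K(t)$ is free over this ring. Therefore $[L:F]$ divides
$r$, and each place above $\infty$ gives a non-zero summand of the isocrystal.
\end{proof}

The isocrystal has a topological basis $(e_j)_{j\in\mathbb Z}$ with
$te_j=e_{j+r}$ and $\tau e_j=e_{j+d}$. A product of powers of $t$ and $\tau$ sends
each $e_j$ to $e_{j-1}$. The only lattices stable under this operator are the
closed spans of the sets $\{e_j:j\le i\}$. Hence $M$ extends uniquely to a chain of
vector bundles $\cE_i\subset\cE_{i+1}$ on $\mathbb P^1$, equal outside $\infty$,
with
\[\deg\cE_i=i,\qquad\cE_{i+r}=\cE_i(\infty),\qquad
\tau\colon\cE_i^{(1)}\to\cE_{i+d}\ \text{ bijective at }\infty.\]
By uniqueness, an isogeny $M'\to M$ with cokernel of dimension $n$ maps $\cE'_0$
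into $\cE_n$. Consecutive degrees in the splitting of $\cE_i$ differ by at most
$1$, since a larger gap would give a $\tau$-stable subbundle.

We now follow the construction of moduli of elliptic sheaves and shtukas
\cite{LRS,Va}; compare also \cite{Ha}. Fix $\nn\in A$ of large degree. Chains
$(\cE_i)$ with such splitting types and a trivialization modulo $\nn$ form a
smooth quasi-projective scheme $\mathcal B$. A point $\cE'$ of $\mathcal B_F$ and a
$d$-plane in its fibre at $\theta$ define a new chain $\cE$, with $\cE_{i+d}$ the
upper modification of $\cE'_i$ along the plane. We let $S$ be the locus where
$\cE\in\mathcal B$ and $\cE'=\cE^{(1)}$. It is quasi-projective over $F$, and its
geometric points are the motives of type $(r,d)$ with a basis of $(M/\nn M)^\tau$.
On a square-zero thickening $\cE^{(1)}$ is determined by the reduction of $\cE$.
So a deformation is the same as a lift of the $d$-plane, and $S$ is smooth of
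dimension $d(r-d)$.

\subsection{Hecke operators and the period map}
For a prime $w$ let $\tilde S\to S$ be the pro-\'etale $\GL_r(A_w)$-torsor of
isomorphisms $\eta\colon A_w^r\to T_w(M)$. The group $\GL_r(F_w)$ acts on
$\tilde S$ over $F$ by $(M,\eta)g=(M',\eta g)$, where $M'$ is the quasi-isogenous
motive with $T_w(M')=\eta g(A_w^r)$.

\begin{prop}\label{p:period}
A uniformizable point $x\in S(\C)$ has a neighbourhood $U$ on which all motives
are uniformizable, $\Lambda$ is constant, and $y\mapsto\ff_y$ is an analytic open
immersion into the Grassmannian.
\end{prop}
\begin{proof}
By Horrocks' theorem $M$ is free near $x$. Let $\Phi_y$ be the matrix of $\tau$,
and let $\Psi_x=\Phi_x\Psi_x^{(1)}$ be the matrix of a basis of $\Lambda$. On a
small polydisc, $B_y=\Psi_x^{-1}\Phi_y\Psi_x^{(1)}$ is close to $1$ in the Gauss
norm. Then $\Psi_y=\Psi_xB_yB_y^{(1)}B_y^{(2)}\cdots$ is analytic in $y$ and
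satisfies $\Psi_y=\Phi_y\Psi_y^{(1)}$. By this equation it is entire in $t$. The
isomorphism $\pp\cong M_y^{(1)}\otimes\C[[z]]$ is given by $\Psi_y^{(1)}$, which is
constant to first order in $y$. By the description of deformations, the period map
has bijective differential.
\end{proof}

We identify $U$ with its image and shrink it when necessary. A basis of $\Lambda$
gives lifts $\tilde y\in\tilde S$ of all $y\in U$, and identifies $V_w$ with
$F_w^r$. If $\gamma\in\GL(V)$ and $y,\gamma^{-1}y\in U$, then by
Theorem~\ref{th:HP} the map $\gamma$ is a quasi-isogeny $M_{\gamma^{-1}y}\to M_y$.

\subsection{Groups attached to a subvariety}\label{ss:groups}
Let $Y\subset S$ be irreducible and $x$ a smooth uniformizable point of $Y$. The
lifts of the points of $Y\cap U$ lie on a unique geometric component $\tilde Y$ of
the preimage of $Y$ in $\tilde S$. Put
\begin{align*}
\cG_w&=\{g\in\GL_r(F_w):\tilde Yg=\sigma\tilde Y\text{ for some }
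\sigma\in\Gal(\Fb/F)\},\\
\Gamma_w&=\cG_w\cap\GL_r(A_w),\qquad
\Delta_w=\{g\in\Gamma_w:\tilde Yg=\tilde Y\}.
\end{align*}
Then $\Gamma_w$ is the Galois image at every generic $y\in Y\cap U$. By
Theorem~\ref{th:Tate}, the group $G=G(M_y)$ and its commutant $L=\End^0(M_y)$ do
not depend on such $y$. For arbitrary $y'\in Y\cap U$, an open subgroup of the
Galois image lies in $\Gamma_w$, because $\tilde Y$ is the only component through
$\tilde y'$. Hence
\begin{equation}\label{eq:spec}
G(M_{y'})\subset G,\qquad L\subset\End^0(M_{y'}).
\end{equation}
The group $\cG_w$ commensurates $\Gamma_w$, so it normalizes $G_{F_w}$ and $L_w$.
Its $L_w$-linear elements form a subgroup of finite index. We call $\cG_w$
\emph{bounded} if this subgroup has relatively compact image in
$\PGL_{L_w}(V_w)$.

\section{Galois action on CM points}\label{s:CM}
Let $x$ be a CM point. Then $E=\End^0(M_x)$ is a field of degree $r$, and
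$O_E^\times$ has order less than $q^r$. Let $p^e$ be the inseparable degree of
$E/F$, put $F'=F^{1/p^e}$, and let $I$ be the set of $F$-embeddings $E\to\C$. Let
$d_\xi$ be the dimension of the generalized $\xi$-eigenspace of
$\operatorname{coker}\tau$. Then $0\le d_\xi\le p^e$ and $\sum d_\xi=d$. Let
$K\subset\Fb$ be a finite normal extension of $F$ which contains the fields
$\xi(E)$ and is separable over them. The \emph{reflex norm} is
\[\rho\colon\Res_{K/F}\mathbb G_m\to\Res_{E/F}\mathbb G_m,\qquad
\rho(\alpha)=\prod_{\xi\in I}\xi^{-1}\bigl(N_{K/\xi(E)}\alpha\bigr)^{d_\xi}.\]
It extends to a polynomial map $K\to E$ over $F$ of degree $d[K:E]$. If $v$ splits
in $K$ and $\PP\mid v$, then $K_\PP=F'_v$, the places of $E$ above $v$ are the
$\xi^{-1}\PP$, and
\begin{equation}\label{eq:split}
\rho(u)=(u^{d_\xi})_{\xi\in I}\in\textstyle\prod_\xi F'_v=E_v
\qquad(u\in K_\PP^\times).
\end{equation}
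We write $\varpi_\PP$ for an idele which is a uniformizer at $\PP$ and $1$
elsewhere.

\begin{prop}\label{p:rec}
The point $x$ is defined over $\Fb$ and uniformizable. If $\sigma\in\Gal(\Fb/K)$
restricts to the Artin symbol of an idele $\alpha$, there is a quasi-isogeny
$\sigma M_x\to M_x$ whose composition with $\sigma$ is multiplication by
$\rho(\alpha)$ on all rational Tate modules.
\end{prop}
\begin{proof}
This is the argument of Shimura and Taniyama. After an isogeny, $M_x$ is a line
bundle on $X\otimes\C$, where $X=\operatorname{Spec}O_E$, and $\tau$ has divisor
$\sum d_\xi[\xi]$. Over any algebraically closed field, a line bundle on $X$ with
\emph{bijective} $\tau$ descends to $\Fq$. Indeed, Frobenius permutes the points at
infinity cyclically, so the bundle extends to the complete curve with $\tau$ still
bijective, and Lang's theorem applies.

Extend $M_x$ to a line bundle over the valuation ring of $\C$. The points $\xi$
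reduce to infinity. So after rescaling on each connected component, $\tau$ is
bijective on the special fibre. That fibre is generated by invariants, which lift
by iterating $\tau$. Thus $M_x$ is uniformizable.

By descent, the pairs (line bundle, $\tau$) with the given divisor and with a level
structure modulo an ideal form a torsor under the corresponding ray class group of
$O_E$. One of them is defined over $\Fb$ by specialization, hence all are. The
group $\Gal(\Fb/K)$ acts on the torsor through a homomorphism to the ray class
group. At almost all $\PP$ the objects have good and pairwise distinct reductions.
There $\tau^{\deg\PP}$ identifies the Frobenius twist of $M$ with $\rho(\PP)M$,
compatibly with level structures. Chebotarev's theorem and passage to the limit
over all levels give the assertion.
\end{proof}

We will use two consequences.
\begin{itemize}
\item[(R1)] For $\alpha\in K_w^\times$ there is $\sigma\in\Gal(\Fb/K)$ with
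$\tilde x\rho(\alpha)=\sigma\tilde x$.
\item[(R2)] For every small compact open subgroup $O\subset K_w^\times$, the group
$\rho(O)$ is the image of an open subgroup of $\Gal(\Fb/K)$ acting on $T_w(M_x)$.
\end{itemize}

\begin{lemma}\label{l:gen}
Let $v$ split in $K$ and $\PP\mid v$. Suppose that $b\in E^\times$ has the same
orders as $\rho(\varpi_\PP)$ at the places above $v$. Then $N_{E/F}(b)$ has order
$d$ at $v$, and $E=F(b)$. Such elements exist in $\rho(K^\times)$.
\end{lemma}
\begin{proof}
The order is $d$ by \eqref{eq:split}. The norm is an $[E:F(b)]$-th power, so
$[E:F(b)]$ divides both $d$ and $r$. The last assertion is weak approximation.
\end{proof}

\section{Monodromy of subvarieties}\label{s:mon}
In this section and the next, $Y\subset S$ is irreducible of positive dimension
and $x$ is a smooth CM point of $Y$. We keep the notation of
Subsection~\ref{ss:groups} and Section~\ref{s:CM}. CM points are algebraic, so
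$a:=\dim_LV>1$. Let $N$ be the derived group of $G$.

\begin{theorem}\label{th:mon}
There are fields $F\subset k_i\subset L$, vector spaces $W_i$ over $k_i$ of
pairwise coprime dimensions $a_i>1$, and a decomposition $V=\bigotimes_LV_i$ with
$V_i=W_i\otimes_{k_i}L$, such that
\[N=\prod_iN_i,\qquad N_i=\Res_{k_i/F}\SL(W_i),\]
and $G$ maps into $\prod_i\Res_{k_i/F}\PGL(W_i)$ modulo $L$-scalars. If $w$ splits
in $K$, then $\Delta_w$ contains an open subgroup of $N(F_w)$.
\end{theorem}
The first step below is in the spirit of Serre's theorem on coprime Hodge--Tate
multiplicities \cite{Se}. The use of Theorem~\ref{th:compact} follows \cite{Pi1}.
\begin{proof}
By (R2) and \eqref{eq:spec}, $\rho$ factors through $G$. Lemma~\ref{l:gen} then
gives:
\begin{equation}\label{eq:det}
\text{for no prime $\ell\mid r$ does $\textstyle\det_F(G(F))$ consist of $\ell$-th
powers in $F$.}
\end{equation}

\emph{Step 1: the tensor decomposition.}
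Since $V$ is a simple $G$-module with commutant $L$, the image $G'$ of $G_L$ in
$\GL_L(V)$ is absolutely irreducible, hence reductive. By \eqref{eq:det} it is not
semisimple, so its centre is the group of scalars. Let $\mu_n$ be the centre of its
derived group. Then $\det_L$ is the $(a/n)$-th power of a character of $G'$, and
\eqref{eq:det} gives $n=a$.

Over $\overline L$ write $V=\bigotimes V_i$ according to the simple factors
$G'_i\subset\SL(V_i)$. Put $a_i=\dim V_i$ and let $\mu_{n_i}$ be the centre of
$G'_i$. Then $n_i\mid a_i$ and $\operatorname{lcm}(n_i)=n=\prod a_i$. So
$n_i=a_i$, and these numbers are pairwise coprime. For any simple group
$n_i\le\operatorname{rank}G'_i+1\le a_i$, and the first inequality is strict
outside type $A$. Hence $G'_i=\SL(V_i)$. The $a_i$ are distinct, so the factors are
defined over $L$. They span central simple algebras of coprime degrees with split
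tensor product. These algebras are therefore split, and the decomposition exists
over $L$.

\emph{Step 2: a non-zero derivative.}
Let $\rho_i(\alpha)$ be conjugation by $\rho(\alpha)$ on $\End_L(V_i)$. It is not
always trivial, because $\rho(K^\times)$ has commutant $E$. We claim that for some
$j\le e$ there is a homomorphism
\[\rho'_i\colon\Res_{K^{p^j}/F}\mathbb G_m\to\Res_{L/F}\PGL(V_i)
\quad\text{with}\quad\rho_i(\alpha)=\rho'_i(\alpha^{p^j}),\quad d\rho'_i\ne0.\]
Suppose first that $F'\subset E$ does not commute with $\End_L(V_i)$. Then $p\mid
r$, so some $d_\xi$ is prime to $p$. By \eqref{eq:split}, the image of $d\rho$ is a
non-zero $F'$-subspace of $E$. It cannot commute with $\End_L(V_i)$, and we take
$j=0$.

Otherwise decompose $V_v=\bigoplus_\xi V_\xi$ at a split prime. The blocks
$V_{\xi'}\to V_\xi$ of an element of $\End_L(V_i)$ are $F'_v$-linear. By
\eqref{eq:split}, $\rho_i(\alpha)$ multiplies each block by a monomial in the
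components $\alpha_\PP\in F'_v$, with exponents of absolute value at most $p^e$.
Let $p^j$ be the largest power of $p$ dividing the exponents for all blocks that
occur. Dividing them by $p^j$ defines $\rho'_i$ over $F_v$, with non-zero
derivative. It is defined over $F$ since it maps $F$-points to $F$-points.

\emph{Step 3: openness.}
Let $w$ split in $K$ and let $O$ be as in (R2). The elements $g\in\Gamma_w$ with
$\tilde Yg=\sigma\tilde Y$ for some $\sigma$ in the corresponding open subgroup of
$\Gal(\Fb/K)$ form an open subgroup of $\Gamma_w$. It equals $\Delta_w\rho(O)$ and
normalizes $\Delta_w$. Let $\Gamma$ be its intersection with $G(F_w)$. The closure
$\Gamma'$ of the commutator group of $\Gamma$ lies in $\Delta_w$ and is Zariski
dense in $N_{F_w}$.

Apply Theorem~\ref{th:compact} to the image of $\Gamma$ in
$\prod_i\PGL(V_i)(L_w)$. As the $a_i$ are distinct, we get closed subrings
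$R_i\subset L_w$ and models $H_i$ of $\PGL(V_i)$ over $R_i$, with $\Gamma'$ open in
$\prod\widetilde H_i(R_i)$. We show that $F_w\subset R_i$.

Choose $\beta\in K^{p^j}$ with $d\rho'_i(\beta)\ne0$. For small $s\in F_w$ the
element $\rho'_i(1+s\beta)$ lies in $H_i(R_i)$. Consider the matrix of
$\operatorname{Ad}\rho'_i(1+s\beta)-1$ in an $R_i$-basis of
$\operatorname{Lie}H_i$. Its entries are power series in $s$ over $L_w$ with values
in $R_i$. At each place $\ww\mid w$ of $L$ its norm is comparable to $|s|$. Hence
the places $\ww$ belonging to one simple factor of $R_i$ induce the same absolute
value on that factor. So some entry $h$ has $h'(0)\ne0$ at all these places. For
$\lambda\in F_w$ the quotient $h(\lambda s)/h(s)$ lies in that factor and tends to
$\lambda$ as $s\to0$. Thus $F_w\subset R_i$.

It follows that $N_{F_w}=\prod\Res_{R_i/F_w}\widetilde H_i$, and that $\Gamma'$ is
open in $N(F_w)$.

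\emph{Step 4: the global form.}
We now have $N=\prod N_i$ with $N_i=N\cap\Res_{L/F}\SL(V_i)$. Let $a_i\ge3$. Then
$\widetilde H_i$ is the special unitary group of an Azumaya algebra with unitary
involution over a quadratic \'etale $R_i$-algebra \cite[\S26]{KMRT}, and it spans
this algebra over $F_w$. So that algebra is $B\otimes F_w$, where $B$ is the linear
span of the image of
\[N_i\to\End_L(V_i)\times\End_L(V_i)^{\mathrm{op}},\qquad g\mapsto(g,g^{-1}),\]
with the exchange involution. The ring $k_i$ of fixed central elements of $B$ lies
in $L$, so it is a field, and $k_i\otimes F_w=R_i$. Hence
$N_i=\Res_{k_i/F}\mathrm{SU}(B)$. Moreover $G$ maps to the Weil restriction of the
adjoint group, because $\Gamma$ does.

Suppose that the centre $k'$ of $B$ is a field. Every $g\in G(F)$ is $u\otimes g'$,
with $u\in B$ a similitude acting on $V_i$ and $g'$ acting on the other factors. As
$N_{k'/k_i}(\operatorname{Nrd}u)$ is an $a_i$-th power, so is $\det_Fg$. This
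contradicts \eqref{eq:det}. Hence $N_i=\Res_{k_i/F}\SL_1(B_i)$ for a central simple
$k_i$-algebra $B_i$ with $B_i\otimes L=\End_L(V_i)$. For $a_i=2$ the same holds,
with $B_i$ the span of $N_i$.

Finally, writing $g=u\otimes g'$ with $u\in B_i^\times$ shows that $\det_Fg$ is an
$\ell$-th power for every common prime divisor $\ell$ of $a_i$ and $[L:k_i]$. By
\eqref{eq:det} there is none. Since $L$ splits $B_i$, the algebra $B_i$ is split.
\end{proof}

\begin{lemma}\label{l:irr}
For almost all $w$, the lattice $\Lambda_w$ is $O_L$-stable and the $L_w$-linear
part of $\Gamma_w$ acts irreducibly on $\Lambda_w/\ww\Lambda_w$ for every place
$\ww\mid w$ of $L$.
\end{lemma}
\begin{proof}
Let $L$ act on the family over a finite \'etale cover of an open subset of $Y$, all
defined over a finite extension of $F$. Fix a prime $w_0$. By Hilbert's
irreducibility theorem some closed point has the generic Galois image modulo a
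given power of $w_0$. If the power is large, Nakayama's lemma shows that the two
images span the same $A_{w_0}$-algebra. By Theorem~\ref{th:Tate} the motive $M$ at
this point has endomorphism algebra $L$ over its residue field. It suffices to
prove irreducibility for $M$, and we may assume that $O_L$ acts.

Reducibility at $\ww$ gives a submotive with
$\ww M\subsetneq M_\ww\subsetneq M$. If this happens infinitely often, then
$M_\ww=\lambda M_{\ww'}$ for some $\ww\ne\ww'$ and $\lambda\in L^\times$, by
Theorem~\ref{th:isog}. Localizing at $\ww$ gives a contradiction.
\end{proof}

\section{Geometric criterion}\label{s:geom}
\subsection{Saturation}
\begin{definition}
The subvariety $Y$ is \emph{$N_i$-saturated at $x$} if $ny\in Y$ for all $y\in Y$
near $x$ and all $n\in N_i(\C)$ near $1$.
\end{definition}

\begin{theorem}\label{th:crit}
If $w$ splits in $K$ and $\cG_w$ is unbounded, then $Y$ is $N_i$-saturated at $x$
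for some $i$.
\end{theorem}
\begin{proof}
The $L_w$-linear part of $\cG_w$ normalizes each factor $J=\SL(W_{i,u})$ of
$N(F_w)$, where $u\mid w$ is a place of $k_i$. By the Skolem--Noether theorem it
acts through $\PGL(W_{i,u})$. For some $(i,u)$ the image is unbounded. The group
$\cG_w\cap J$ is open in $J$ by Theorem~\ref{th:mon}, so $J\subset\cG_w$ by
Theorem~\ref{th:prasad}.

The group $\cG_w$ acts on the residue field of the point of the $F$-scheme
$\tilde S$ defined by $\tilde Y$, and hence on the algebraic closure of $F$ in that
field. As $J$ has no non-trivial finite quotient, it acts trivially on the latter.
Thus $\tilde YJ=\tilde Y$.

Let $\Theta$ be the group of those $\gamma\in N_i(F)$ which preserve $\Lambda$ away
from $w$, are trivial modulo $\nn$, and satisfy $\tilde Y\gamma=\tilde Y$. The last
condition holds on an open subgroup of $N_i(F_w)$ containing $J$. By strong
approximation for $\SL(W_i)$ with respect to $u$, the group $\Theta$ is dense in
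$N_i(F_\infty)$. For $\gamma\in\Theta$ near $1$ and $y\in Y$ near $x$, the lift of
$\gamma^{-1}y$ is $\tilde y\gamma$. So $\gamma^{-1}y\in Y$. Since $N_i$ is smooth,
an analytic function near $1\in N_i(\C)$ which vanishes on the $F_\infty$-points is
zero. The theorem follows.
\end{proof}

\subsection{Local product structure}
For $y\in Y\cap U$ let $\nu(y)$ be the sum of the squares of the lengths of the
indecomposable summands of the $L\otimes_F\C$-module $\ff_y$. We call $x$
\emph{regular} if $\nu(x)$ is the value of $\nu$ at generic points. The action of
$L$ on $\operatorname{coker}\tau$ is algebraic over a finite cover of an open subset
of $Y$. Hence all CM points in some dense open subset of $Y$ are regular.

\begin{prop}\label{p:prod}
Let $x$ be regular. Then $G(\C)x$ equals $D:=N(\C)x$, and contains a neighbourhood
of $x$ in $Y$. With $D_i=N_i(\C)x$ there is a natural bijection $D=\prod D_i$, and
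$G(\C)$ acts on $D_i$ through its conjugation action on $\End_L(V_i)\otimes_F\C$.
\end{prop}
\begin{proof}
Let $y$ be generic. The lattices $\pp$ and $\qq$ define two fibre functors over
$\C[[z]]$ on the category generated by $M_y$. They are isomorphic because $G$ is
smooth. So $\qq_y\in G(\C((z)))\pp$, and Theorem~\ref{th:mon} gives
\begin{equation}\label{eq:tensor}
\qq_y=\lambda\cdot\textstyle\bigotimes_i\qq_i,\qquad
\lambda\in(L\otimes_F\C((z)))^\times.
\end{equation}
Here $\qq_i$ is a lattice in $W_i\otimes_F\C((z))$ over $k_i\otimes_F\C[[z]]$, and
the tensor product is taken after extension to $L$. The ring $k_i\otimes_F\C[[z]]$
is a product of discrete valuation rings.

The lattices \eqref{eq:tensor} form countably many $N(\C[[z]])$-orbits, each
obtained by fixing $\lambda$ and the elementary divisors of the $\qq_i$. Each orbit
is the product of the orbits of the $\qq_i$, and is stable under $G(\C[[z]])$. The
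action on period points factors through $G(\C)$. The closure of an orbit is the
image of a product of Schubert varieties. At a boundary point the elementary
divisors of each $\qq_i$ are dominated by the original ones, strictly for some $i$.
So $\nu$ is strictly smaller there.

By Baire's theorem, $Y\cap U$ lies in the closure of one orbit. If we choose the
orbit minimal, it contains a generic point of $Y$. As $x$ is regular, it is not on
the boundary. All assertions follow.
\end{proof}

\section{Good primes and suitable Hecke operators}\label{s:primes}
Let $Z\subset S$ be irreducible of positive dimension, with a regular CM point
$x_0$. The symbols $L$, $a$, $\tilde Z$, $\cG_w$ refer to $(Z,x_0)$. Choose a smooth
affine open subset $Z^\circ\ne\emptyset$, embedded in an affine space, over which
$M$ is free, and choose a basis. Let $k_0$ be a finite Galois extension of $F$ such
that $\Gal(\Fb/k_0)$ preserves these data. For a CM point $x$ we take for $K=K_x$
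the compositum of $k_0$ and the fields $\xi(E)$. Its degree is bounded. The letter
$c$ denotes positive constants independent of $x$.

\subsection{A fixed prime}
By Chebotarev's theorem there is a prime $w$ which splits in $K_{x_0}$, satisfies
Lemma~\ref{l:irr}, and has $|w|\equiv1$ modulo the prime-to-$p$ part of $r!$. We fix
it. It splits in $L$ and in $k_0$.

\begin{prop}\label{p:fixed}
Assume that $\cG_w$ is bounded. Then there is a dense open subset
$Z_1\subset Z^\circ$ such that for every CM point $x\in Z_1$:
\begin{enumerate}
\item[(a)] $\rho(O_{K,w}^\times)$ stabilizes $T_w(M_x)$;
\item[(b)] $E$ is separable over $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $T=A_w^r$. The group $\cG_w$ acts with bounded orbits on the building of
$\PGL_{L_w}(V_w)$, so it fixes a point. By Lemma~\ref{l:irr} this point is the class
of $T$. Thus
\begin{equation}\label{eq:vertex}
gT\in L_w^\times T\qquad\text{for all }g\in\cG_w.
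\end{equation}
For a CM point $x\in Z^\circ$ choose a lift $\tilde x\in\tilde Z$. It gives
inclusions $L_w\subset E_w\subset\End(F_w^r)$. Consider the condition
\begin{equation}\label{eq:star}
\rho(\alpha)T\in L_w^\times T\qquad\text{for all }\alpha\in K_w^\times.
\end{equation}
For a unit $\alpha$, determinants show that $\rho(\alpha)T\in L_w^\times T$ means
$\rho(\alpha)T=T$. So \eqref{eq:star} implies (a).

\emph{Step 1: if \eqref{eq:star} fails, it fails for some $\rho(\alpha)$ in a compact
subset of $\GL_r(F_w)$ independent of $x$.}
Let $\varpi$ be a uniformizer of $F_w$. By Lagrange interpolation, a matrix
polynomial of bounded degree which is integral on $\varpi A_w$ has its value at $1$
in $\varpi^{-c}\End(T)$. Let $n\ge1$ be minimal such that
$\rho(1+\varpi^nO_{K,w})$ stabilizes $T$. Applying interpolation to
$\lambda\mapsto\rho(1+\lambda\varpi^{n-1}\beta)$, for $\beta\in O_{K,w}$, gives
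\[\rho(1+\varpi^{n-1}O_{K,w})\subset\varpi^{-c}\End(T).\]
If $n>1$, the left side is a group which does not stabilize $T$, and we are done.
If $n=1$, the bound applies to the units and to the $\varpi_\PP$. These generate
$K_w^\times$, and their images have determinants of bounded order.

\emph{Step 2: \eqref{eq:star} holds on a dense open subset.}
Otherwise, by Step 1 and (R1), there is one $g$ with $gT\notin L_w^\times T$ such
that $\tilde xg$ lies over $Z$ for a Zariski dense set of $x$. This is a closed
condition at a finite level of the tower. So $\tilde Zg$ lies over $Z$, and equals
$\tilde Zh$ for some $h\in\GL_r(A_w)$. Then $gh^{-1}\in\cG_w$ contradicts
\eqref{eq:vertex}.

\emph{Step 3: \eqref{eq:star} implies (b).}
Let $f$ be the residue degree of $K/F$ at $w$. For an embedding $j\colon L\to\C$
let $I_j\subset I$ be the set of its extensions, and put
$d_j=\sum_{\xi\in I_j}d_\xi$. Fix places $\PP$ of $K$ and $\ww$ of $L$ above $w$.
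There is exactly one $j$ with $j^{-1}\PP=\ww$. For a place $u\mid\ww$ of $E$ let
$d_u$ be the sum of the $d_\xi$ with $\xi^{-1}\PP=u$. In the valuation normalized
for $L_\ww$, the component of $\rho(\varpi_\PP)$ at $u$ has order
$fd_u/[E_u:L_\ww]$. By \eqref{eq:star} this is an integer independent of $u$, so it
equals $fd_j/a$. Hence $a$ divides $fd_j$ and $[E_u:L_\ww]\,d_j$.

As $\PP$ varies, $j$ takes all values. Since $\sum d_j=d$ is prime to $a$, we get
$a\mid f$ and $[E_u:L_\ww]=a$. So the decomposition group $\mathfrak D$ of $\PP$ is
transitive on each $I_j$.

The group $\mathfrak D$ acts faithfully on $I$, as $w$ splits in $k_0$. By the
congruence on $|w|$, its quotient by wild inertia is abelian. Hence its Sylow
$p$-subgroup is normal. The orbits of this subgroup have $p$-power lengths dividing
$|I_j|$, so its exponent divides $|I_j|$. Since $\mathfrak D$ has a cyclic quotient
of order $f$, the $p$-part of $f$ divides $|I_j|$, and so does that of $a$. But
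$a/|I_j|$ is the inseparable degree of $E/L$. It must therefore be $1$.
\end{proof}

\subsection{Existence of good primes}
For a CM point $x$ let $n(x)$ be the size of its $\Gal(\Fb/K)$-orbit.

\begin{definition}
A prime $v$ is \emph{good} for $x$ if it splits in $K$ and
$\rho(\varpi_\PP)T_v(M_x)\subset T_v(M_x)$ for all $\PP\mid v$.
\end{definition}

\begin{prop}\label{p:good}
For every $\varepsilon>0$ there is $c_\varepsilon$ such that every CM point $x$ has
a good prime with $|v|\le c_\varepsilon n(x)^\varepsilon$.
\end{prop}
\begin{proof}
Let $g$ be the genus of $K$. By the effective Chebotarev theorem
\cite[Proposition 6.4.8]{FJ}, for $X\ge c(g+1)^3$ at least $X^{1/2}$ primes of norm
at most $X$ split in $K$.

We bound $g$ by a pigeonhole argument, as in \cite{AD,Ya}. Choose $g$ places of $K$
above distinct split primes of norm at most $c(g+1)^3$, and fix $l\ge1$. If
$n(x)<\binom gl$, two different products $\mathfrak a,\mathfrak b$ of $l$ of these
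places act on $x$ in the same way. By Proposition~\ref{p:rec},
$\rho(\mathfrak a/\mathfrak b)=bO_E$ for some $b\in E^\times$. Lemma~\ref{l:gen},
applied to $b$ or $b^{-1}$, gives $E=F(b)$. Since $E$ has one infinite place,
$[E:\Fq(b)]\le cl\log(g+2)$. Castelnuovo's inequality, applied to $E=\Fq(t,b)$ and
then to the compositum $K$, gives $g\le cl\log(g+2)$. This fails for large $g$. As
$l$ is arbitrary, $g+1\le c_\varepsilon n(x)^\varepsilon$.

Let $h$ be the number of primes $v$ for which $\rho(O_{K,v}^\times)$ does not
stabilize $T_v(M_x)$. The unit ideles move the adelic Tate module to at least $2^h$
lattices. Two of them give isomorphic motives only if they differ by an element of
$O_E^\times$. Hence $2^h\le q^rn(x)$.

So there is a split prime $v$, not among these $h$, with
$r+1<|v|\le c_\varepsilon n(x)^\varepsilon$. The polynomial
$u\mapsto(u^{d_\xi})_\xi$ of \eqref{eq:split} has degree less than $r$ and maps units
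into $\End(T_v(M_x))$. Interpolating from the points $\varpi_\PP+\zeta$, with $\zeta$
a non-zero constant of $F_v$, shows that $v$ is good.
\end{proof}

\subsection{Subvarieties stable under a Hecke operator}
The following intersection argument is of the kind used in \cite{EY,KY,Hu}.

\begin{prop}\label{p:cut}
All but finitely many CM points $x\in Z^\circ$ are smooth points of an irreducible
subvariety $Y\subset Z$ of positive dimension such that $\rho(\varpi_\PP)$ lies in
the group $\cG_v$ of $(Y,x)$, for some prime $v$ split in $K$ and some $\PP\mid v$.
\end{prop}
\begin{proof}
Take $v$ from Proposition~\ref{p:good}, put $g=\rho(\varpi_\PP)$, and let $\sigma$
be as in (R1). Then $v^dM_x\subset M_{\sigma x}\subset M_x$, with $v$ viewed as an
element of $A$.

Let $Y\subset Z^\circ$ be irreducible, closed and contain $x$. We start with
$Y=Z^\circ$. Let $Y^+$ be the union of its $\Gal(\Fb/K)$-conjugates, and
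$\delta=\deg Y^+$. If $x$ is singular on $Y^+$, we replace $Y$ by a component
through $x$ of the singular locus. That locus is cut out by equations of degree at
most $c\delta$, so its degree is at most $(c\delta)^c$.

Otherwise let $\mathcal T$ be the variety of tuples $(y,y',P,P')$, with
$y,y'\in Y^+$ and matrices $P,P'$ of degree at most $c\deg v$ in $t$, such that
\[\Phi_yP^{(1)}=P\Phi_{y'},\qquad PP'=v^d,\]
and $P$ respects the level structures. Isogenies extend to the chains of
Section~\ref{s:S}, so for suitable $c$ the inclusion $M_{\sigma x}\subset M_x$ is a
point of $\mathcal T$. The projection to $y$ has finite fibres. There are at most
$c\deg v$ equations, of bounded degree. By B\'ezout's inequality,
$\deg\mathcal T\le|v|^c\delta^2$. Also $\mathcal T$ is stable under $\Gal(\Fb/K)$.

Take a component of $\mathcal T$ through our point. If its dimension is less than
$\dim Y$, we replace $Y$ by the closure of its projection. If not, consider the
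Hecke correspondence parametrizing these inclusions $M'\subset M$, with its two
\'etale maps to $S$. The two preimages of $Y^+$ are smooth at our point and meet in
dimension $\dim Y$. So they agree near it. This means $\tilde Yg=\sigma\tilde Y$, and
we stop.

The process stops after at most $\dim Z$ replacements, with $\deg Y^+\le|v|^{c}$ for
a constant $c$ independent of $\varepsilon$. If $\dim Y>0$, its closure in $Z$ is as
required. If $Y=\{x\}$, then $n(x)\le(c_\varepsilon n(x)^\varepsilon)^c$. For
$\varepsilon=1/(2c)$ this bounds $n(x)$, and hence $|v|$. For a given $v$ the
process can produce only finitely many subvarieties, whatever $x$ is. So there are
finitely many such $x$.
\end{proof}

\section{The Andr\'e--Oort conjecture for coprime rank and dimension}\label{s:proof}

\subsection{Saturation in one factor}
\begin{prop}\label{p:sat}
Let $Z\subset S$ be irreducible of positive dimension, with Zariski dense CM
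points. At every regular CM point $x_0$, it is $N_i$-saturated for some $i$.
\end{prop}
\begin{proof}
By Theorem~\ref{th:crit} it suffices to show that $\cG_w$ is unbounded for the prime
$w$ of Section~\ref{s:primes}. Assume that it is bounded. Choose a CM point
$x\in Z_1$ to which Proposition~\ref{p:cut} applies, and let $Y$, $v$, $\PP$ be as
there.

The generic endomorphism field $L_Y$ of $Y$ satisfies $L\subset L_Y\subsetneq E$.
By Proposition~\ref{p:fixed}(b), $E/L_Y$ is separable. So the fibres of the
restriction map from $I$ to the embeddings of $L_Y$ have $[E:L_Y]$ elements. This
number does not divide $d$, so $d_\xi$ is not constant on all fibres. By
\eqref{eq:split}, $\rho(\varpi_\PP)$ generates an unbounded group modulo
$L_{Y,v}^\times$. By Theorem~\ref{th:crit}, $Y$ is saturated at $x$ under a factor
$N'$ of its derived group.

For $\gamma\in N'(F)$ near $1$ at $\infty$, the point $\gamma^{-1}x$ therefore lies
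in $Y\cap Z_1$. It is a CM point, quasi-isogenous to $x$, with lattice
$\gamma\Lambda$. By Proposition~\ref{p:fixed}(a), $\rho(O_{K,w}^\times)$ stabilizes
$\gamma\Lambda_w$. By weak approximation this holds for all $\gamma\in N'(F_w)$. So
for $g\in\rho(O_{K,w}^\times)$ the map $\gamma\mapsto\gamma^{-1}g\gamma$ is bounded on
$N'(F_w)$. On each root subgroup it is polynomial, hence constant. Thus $N'(F_w)$
lies in the commutant of $\rho(O_{K,w}^\times)$, which is the commutative algebra
$E_w$. This is absurd.
\end{proof}

\subsection{Inductive proof}
\begin{proof}[Proof of Theorem~\ref{th:A}]
A CM point is special, because its group $G$ lies in $\Res_{E/F}\mathbb G_m$ and so
fixes $\ff$. Let $Y$ be special of positive dimension, with $x$ as in the
definition. Then $\nu$ is constant near $x$, so $x$ is regular and $Y$ agrees with
$N(\C)x$ near $x$. The points $\gamma x$, for $\gamma\in N(F)$ near $1$, have CM. They
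are Zariski dense in $Y$, by the last argument in the proof of
Theorem~\ref{th:crit}.

Conversely, let $Z$ have Zariski dense CM points. Then it is defined over $\Fb$. We
use induction on $\dim Z$ and assume $\dim Z>0$. Let $x$ be a regular CM point. By
Proposition~\ref{p:prod} it suffices to show that $\dim Z\ge\dim D$. By
Proposition~\ref{p:sat} we may assume that $Z$ is $N_1$-saturated at $x$. Collect the
other factors by writing
\[V=V_1\otimes_LV_*,\qquad N=N_1\times N_*,\qquad D=D_1\times D_*,\]
and put $\mathcal A=\End_L(V_*)\subset\End_F(V)$.

\emph{Step 1: a slice.}
An element of $\rho(K^\times)$ generating $E$ acts on $\End_L(V_1)$ by an inner
automorphism. Its fixed algebra $E_1=E\cap\End_L(V_1)$ has dimension at least $a_1$
over $L$. Being a field, it has degree exactly $a_1$.

Let $y\in Z$ be generic and near $x$. Orbit maps are open, so $y=n_1n_*x$ with
$n_1\in N_1(\C)$ and $n_*\in N_*(\C)$ near $1$. By saturation, $y'=n_*x$ lies in $Z$.
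Let $Z'\subset Z$ be its Zariski closure over $\Fb$. The field $E_1$ commutes with
$N_*$, so it acts on $M_{y'}$. Since $E_1\ne L$, we have $Z'\ne Z$.

By \eqref{eq:spec}, $\mathcal A$ is the Betti realization of submotives of
$M_y\otimes M_y^\vee$ and of $M_{y'}\otimes M_{y'}^\vee$. Their Hodge--Pink lattices
agree, because $\qq_y\in N_1(\C[[z]])\qq_{y'}$ and $N_1$ centralizes $\mathcal A$. By
Theorem~\ref{th:HP}, the identity of $\mathcal A$ is an isomorphism between them.

\emph{Step 2: CM points are dense in $Z'$.}
Let $R\subset Z\times Z'$ be the closure of $(y,y')$ over $\Fb$. It dominates both
factors. An open subgroup of its generic Galois image consists of pairs $(g,g')$
which induce the same automorphism of $\mathcal A_w$, with $g'$ commuting with $E_1$.
Up to conjugation, the same is true at every smooth point of $R(\Fb)$.

Suppose that the first coordinate of such a point has CM. On an open subgroup the
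elements $g$ commute. We can write $g'=b\otimes g'_*$ with $b\in E_{1,w}^\times$, and
the elements $g'_*$ commute modulo scalars. So the commutators of the $g'$ are
$a$-th roots of unity in $L_w$, and a smaller open subgroup acts commutatively. This
subgroup lies in its own commutant, which is commutative by Theorem~\ref{th:Tate}
and Lemma~\ref{l:simple}. The commutant is therefore its own centralizer, and has
dimension $r$. So the second coordinate has CM. Such points are dense in $R$, which
proves the claim.

\emph{Step 3: dimensions.}
By induction $Z'$ is special. Hence $\dim Z'$ is the dimension of
$G(M_{y''})(\C)\ff_{y''}$ for some generic point $y''$ of $Z'$. This dimension can be
computed with the algebraic fibre functor $M\mapsto M^{(1)}/zM^{(1)}$. So it is the
same for $y'$, which is conjugate to $y''$ over $\Fb$. By Step 1, $G(M_{y'})$ and
$G$ have the same image in $\GL(\mathcal A)$. By Proposition~\ref{p:prod},
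$G(M_{y'})(\C)$ is then transitive on $D_*$. Therefore $\dim Z'\ge\dim D_*$.

By \eqref{eq:spec} applied to $Z'$, the field $E_1$ preserves the period points of
$Z'$ near $y'$. As $V_1$ has dimension one over $E_1$, only finitely many lattices in
$D_1$ are $E_1$-stable. So near $y'$ the variety $Z'$ lies in one fibre of
$D\to D_1$. Its translates by elements of $N_1(\C)$ near $1$ lie in $Z$. Hence
\[\dim Z\ge\dim D_1+\dim Z'\ge\dim D.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Changes of level and restriction of the coefficient ring to a subring $\Fq[t]$
preserve and reflect special subvarieties in Breuer's sense \cite[\S3]{Hu}. So we
may work in $S$ with $d=1$. Let $Z$ be irreducible with dense CM points and generic
endomorphism field $L$. By \cite[Theorem 0.2]{Pi1}, $G=\Res_{L/F}\GL_L(V)$. The orbit
of an $L$-stable line is $\mathbb P^{a-1}$, so $\dim Z=a-1$ by Theorem~\ref{th:A}.
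On the other hand $Z$ lies in a Drinfeld modular subvariety with reflex field $L$,
which has dimension $a-1$. So $Z$ is one of its components.
\end{proof}

\section{Counterexamples in the non-coprime case}\label{s:counter}
We now prove Theorem~\ref{th:C}. Put $d_0=d/(m+1)$ and $E=\Fq(s)$, where
$s^{r_0}=t$. Since $p\mid r_0$, the derivation $\partial=d/ds$ of $\C(s)$ is
$\C(t)$-linear.

\subsection{The family}
Write $r_0=p^er_1$ with $p\nmid r_1$. Then
$t-\theta=\prod_{\zeta^{r_1}=1}(s-\zeta\vartheta)^{p^e}$. Write $d_0=n+jp^e$ with
$0<n<p^e$. We have $p\nmid n$ and $j<r_1$. Let $f$ be the product of
$(s-\vartheta)^n$ and $j$ of the factors $(s-\zeta\vartheta)^{p^e}$ with $\zeta\ne1$.
Then
\[\deg f=d_0,\qquad\partial f=\frac{nf}{s-\vartheta},\qquad
(s-\vartheta)f\mid t-\theta.\]
For $c\in\C^m$ let $M_c=\C[s]^{m+1}$, viewed as a $\C[t]$-module, with
\[\tau(x_0,\dots,x_m)=f\cdot\Bigl(x_0^{(1)}+\sum_{i=1}^m
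\frac{c_ix_i^{(1)}}{s-\vartheta},\ x_1^{(1)},\dots,x_m^{(1)}\Bigr).\]
The cokernel has dimension $d$ and is killed by $(s-\vartheta)f$. The lattice
$W=\C[[1/s]]^{m+1}$ satisfies $\tau W=s^{d_0}W$. So $M_c$ has type $(r,d)$. It is an
extension
\begin{equation}\label{eq:ext}
0\to Q\to M_c\to Q^m\to0,
\end{equation}
where $Q=\C[s]$ with $\tau x=fx^{(1)}$. The motive $Q$ has coprime type
$(r_0,d_0)$, so $\End^0(Q)=E$ by Lemma~\ref{l:simple}.

\subsection{Proof of Theorem~\ref{th:C}}
\emph{Part (i).} Choose $\Omega\in\C\langle s\rangle^\times$ with
$\Omega=f\Omega^{(1)}$, given by the usual infinite product. Choose
$\beta_i=\sum_l\beta_{il}s^l\in\C\langle s\rangle$ with
\begin{equation}\label{eq:AS}
\beta_i-\beta_i^{(1)}=\frac{c_i}{s-\vartheta},\qquad\text{that is,}\qquad
\beta_{il}^q-\beta_{il}=c_i\vartheta^{-l-1}.
\end{equation}
Let $u_0,\dots,u_m$ be the standard basis. The vectors $e_0=\Omega u_0$ and
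$e_i=\Omega(u_i+\beta_iu_0)$ are $\tau$-invariant. So $M_c$ is uniformizable, and
they form an $\Fq[s]$-basis of $\Lambda$. On the disc $|s|<|\vartheta|^q$ the
function $\Omega^{(1)}$ is a unit and $\beta_i^{(1)}$ is holomorphic. Hence $f\qq_c$
is generated by $e_0$ and the $e_i-c_ie_0/(s-\vartheta)$. Let $\qq'$ be the lattice
generated by $e_0$ and the $(s-\vartheta)e_i$, which does not depend on $c$. Then
\[f\qq_c=\qq'+\sum_{i=1}^m\C\cdot\Bigl(e_i-\frac{c_i}{s-\vartheta}\,e_0\Bigr).\]
So the period map identifies $\mathbb A^m$ with an affine chart of a projective
space inside the Grassmannian.

\smallskip
\emph{Part (ii).} The sequence \eqref{eq:ext} splits up to isogeny if and only if
for each $i$ there is $P\in\End_{\C[t]}(\C[s])\otimes_AF$ with
\begin{equation}\label{eq:P}
P(fx^{(1)})=f\cdot\Bigl((Px)^{(1)}+\frac{c_ix^{(1)}}{s-\vartheta}\Bigr)
\qquad\text{for all }x.
\end{equation}
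Take $P=\alpha\partial+b$ with $\alpha\in E$ and $b\in\C(s)$. By the Leibniz rule,
\eqref{eq:P} becomes
\begin{equation}\label{eq:b}
b^{(1)}-b=\frac{n\alpha(s)-c_i}{s-\vartheta}.
\end{equation}
If $c_i\in k$, choose $\alpha$ with $n\alpha(\vartheta)=c_i$. The right side of
\eqref{eq:b} then lies in $\C\otimes_{\Fq}E$, on which $b\mapsto b^{(1)}-b$ is
surjective. So for $c\in k^m$ the motive $M_c$ is isogenous to $Q^{m+1}$, and it has
CM.

Conversely, let $M_c$ have CM. Up to isogeny it is a sum of motives, each acted on
by a field of degree equal to its rank. The socle of such a summand is stable under
the field, so it has full rank. Thus $M_c$ is semisimple, and \eqref{eq:P} has a
solution $P$. The commutator $\alpha=Ps-sP$ commutes with $\tau$, so $\alpha\in E$.
Then $P-\alpha\partial$ commutes with $s$, so it is multiplication by some
$b\in\C(s)$, and \eqref{eq:b} holds.

In the infinite set $\{\vartheta^{q^l}:l\in\mathbb Z\}$, a function $b^{(1)}-b$ has
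either no pole or at least two. The right side of \eqref{eq:b} has at most one
there. So it has none, and $c_i=n\alpha(\vartheta)\in k$.

\smallskip
\emph{Part (iii).} Take an elliptic curve over $k$ of positive rank, for example
from \cite{Ul}. Let $Z$ be its affine Weierstrass model in the plane
$c_3=\dots=c_m=0$. By (ii) it has infinitely many CM points. Orbits of connected
linear groups are unirational. So by (i) the period image of $Z$ is nowhere open in
an orbit.

It remains to compare the generic groups. The $t$-adic Tate module is spanned over
$\Fq[[s]]$ by the $e_i$, where we take $\beta_i=0$ for $i\ge3$. The Galois group of
$\Fb(Z)$ acts by translating $(\beta_1,\beta_2)$ by elements of $\Fq[[s]]^2$.
Suppose that not all translations occur. By \eqref{eq:AS} and Artin--Schreier
theory, some combination $\lambda_1c_1+\lambda_2c_2$ is then of the form $h^p-h$ with
$h\in\Fb(Z)$. Here $(\lambda_1,\lambda_2)\ne0$, because $\vartheta$ is transcendental
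over $\Fq$. This function has a single pole, of order $2$ or $3$. So $h$ would have a
single simple pole, which is impossible in genus one.

Thus all translations occur, on $Z$ and a fortiori on the plane. Over a common field
of definition, both Galois images are the product of this group of translations and
the same group of scalars, given by the action on $\Omega$. By
Theorem~\ref{th:Tate} the generic motivic Galois groups agree. \qed

\end{document}
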